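\documentclass{amsart}

\usepackage{amssymb,amsmath}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\wt}{\widetilde}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title[Beyond Simple Homotopy Type]
{Unoriented String Topology and Configuration Spaces Are Not Simple Homotopy Invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the loop coproduct of string topology, taken equivariantly for the reversal of loops, distinguishes closed manifolds that are simple homotopy equivalent and h-cobordant. We prove the same for the homotopy type of the ordered configuration space of $k$ points, for every $k\geq 3$, and of the unordered one, for every $k\geq 2$. Both results come from an invariant of the symmetric, local inner product on the chains of a manifold. On a boundary $\partial T$, this invariant is a logarithmic derivative of the Reidemeister torsion of $T$.
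\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

T. Tradler introduced in \cite{T} a BV-operator on the Hochschild cohomology of an algebra with a symmetric $\infty$-inner product. The main example is the cochain algebra of a closed manifold, where the inner product can be constructed locally \cite{TZ}, and the purpose was an algebraic description of the string topology of M. Chas and D. Sullivan \cite{CS}. Behind this lies one of the original questions of the subject: how much does string topology know about a manifold?

The BV-algebra depends only on the oriented homotopy type \cite{CKS}, and for simply connected manifolds it is rationally a Hochschild cohomology \cite{FT}. The loop coproduct of \cite{S,GH} knows more, since F. Naef showed that it distinguishes two homotopy equivalent lens spaces \cite{N}. Its failure of invariance is, however, determined by the Whitehead torsion, so that it is a simple homotopy invariant \cite{NS,KP}. Configuration spaces, from which the coproduct is built \cite{NW}, have a parallel history. R. Longoni and P. Salvatore showed that they distinguish the same two lens spaces \cite{LS}, and this left open whether they are simple homotopy invariants of closed manifolds.

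We show here that the symmetry and the locality of the inner product, taken together, carry more information than the simple homotopy type. There are two statements, one about loops and one about configurations. The coproduct commutes with the reversal of loops, and therefore refines to an operation $\vee$ on the $\Z/2$-equivariant homology of the free loop space with $\F_2$-coefficients, see definition \ref{def-coproduct}. The first statement is proved in section \ref{two-points}.

\begin{thm}\label{string-thm}
In every even dimension $d\geq 8$ there are closed, oriented, smooth manifolds $M$ and $N$, which are simple homotopy equivalent and h-cobordant, such that no homotopy equivalence $M\to N$ commutes with the equivariant coproduct $\vee$. More precisely, there is a class $\Phi$ of degree $d$ with $\vee\Phi=0$, such that $\vee(\varphi_*\Phi)\neq 0$ for every homotopy equivalence $\varphi:M\to N$.
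\end{thm}

By the results quoted above, these manifolds have the same BV-algebra and the same non-equivariant coproduct. They are told apart as follows. The inner product on chains is a cocycle $U$ on $M\times M$. Locality means that $U$ is supported on the diagonal, and symmetry means that it extends to the homotopy quotient by the flip. With acyclic local coefficients, $U$ has a primitive, and the restriction of this primitive to the diagonal gives a cohomology class $\eta$. Without the symmetry, $\eta$ measures the Reidemeister torsion of $M$. With the symmetry, and in characteristic two, it measures the torsion of any acyclic manifold \emph{bounded} by $M$, see lemma \ref{main-lemma}. It thus detects the torsion of an h-cobordism, even if the homotopy equivalence between the two ends is simple.

Since $\eta$ depends on the flip, one might expect ordered configurations not to see it. But two points can be interchanged by a sequence of collisions with a third one, and this turns $\eta$ into a Massey product. Write $\Conf_k(M)$ for the space of $k$ distinct, ordered points in $M$, and $B_k(M)=\Conf_k(M)/\Sigma_k$. In section \ref{three-points} we obtain the second statement.

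\begin{thm}\label{conf-thm}
In every even dimension $d\geq 22$ there are closed, parallelizable, smooth manifolds $M$ and $N$, which are simple homotopy equivalent and h-cobordant, such that
$$ \Conf_k(M)\not\simeq \Conf_k(N) \text{ for all } k\geq 3, \qquad B_k(M)\not\simeq B_k(N) \text{ for all } k\geq 2. $$
\end{thm}

Several of the ideas have earlier sources. The use of Massey products on covers of configuration spaces comes from \cite{LS}, and the idea of testing the coproduct on the orbits of a circle action from \cite{N}. That the restriction of a non-equivariant primitive to the diagonal is a logarithmic derivative of torsion is known in various forms, see \cite{Le} in dimension three and \cite{NS} in terms of the Dennis trace to Hochschild homology. For related work on Poincar\'e diagonals, see \cite{KN}. In surgery theory, h-cobordisms with self-dual torsion are governed by the Rothenberg sequence, and self-dual refinements of torsion were studied by M. Weiss and B. Williams \cite{WW}. The new ingredients are the symmetric class $\eta$, its value on boundaries, and its detection by loops and by ordered triples.

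All our manifolds have as fundamental group the dihedral group of order $28$. We do not settle the simply connected case, where the real homotopy type of configuration spaces is known to be invariant \cite{CW,I}, nor the conjecture of \cite{T} on the two BV-algebras. It would be interesting to know how much of the surgery obstruction groups can be seen by string topology.

\section{The two-point case}\label{two-points}

This section contains the construction of $\eta$ and the proof of theorem \ref{string-thm}.

Let $D=\langle r,s\mid r^{14}=s^2=(rs)^2=1\rangle$, with subgroups $C=\langle r\rangle$ and $C_7=\langle r^2\rangle$. Let $\F=\F_8$, fix a primitive seventh root of unity $\zeta\in\F$, and define $\chi:C\to\F^\times$ by $\chi(r)=\zeta$. Cochains are normalized singular cochains with coefficients in $\F$ and differential $\delta$. In particular there are no signs. A cochain is \emph{supported} on a subset if it vanishes on all simplices that miss this subset. The letters $a,b,c$ stand for non-zero elements of $\Z/7$. We write $w:D\to\F_2$ for the homomorphism with kernel $C$, and $\xi:D\to\F_2$ for either homomorphism with $\xi(r)=1$. We also regard $w$ and $\xi$ as cohomology classes of degree one.

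Suppose that a finite group $G$ acts on a space $Z$, and let $\lambda:G\to\F^\times$ be a character. A cochain $x$ has \emph{type} $\lambda$, if $g^*x=\lambda(g)x$ for all $g\in G$. For a free action, these cochains compute the twisted Borel cohomology $H^\bullet_G(Z;\lambda)$. The spectral sequence of the Borel construction gives the following.

\begin{lem}\label{vanishing}
If a normal $7$-subgroup of $G$ acts trivially on $H^\bullet(Z)$, and $\lambda$ is non-trivial on this subgroup, then $H^\bullet_G(Z;\lambda)=0$.
\end{lem}

A compact, connected, smooth manifold with fundamental group $D$ is called \emph{admissible}, if $C_7$ acts trivially on the cohomology of its universal cover. If there is a boundary, we require it to be connected, and its inclusion to be an isomorphism on $\pi_1$. By Poincar\'e--Lefschetz duality, the boundary is then admissible as well.

\begin{defn}[The class $\eta$]\label{def-eta}
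Let $M$ be closed and admissible of dimension $d$, with universal cover $\wt M$. For $g\in D$, let $\Delta_g=\{(x,gx)\}\subset\wt M\times\wt M$. Let $G$ be the group generated by $C\times C$ and the involution
$$ \sigma(x,y)=(sy,sx). $$
It acts freely on $\wt M\times\wt M\times S^\infty$, where $\sigma$ acts antipodally on $S^\infty$. The subgroup $H$ generated by $\sigma$ and the diagonal copy of $C$ is normal, and preserves $\Delta_h$ for each $h\in C$. The map $h\mapsto(1,h)$ identifies $C$ with $G/H$. Thus $C$ acts freely on
$$ X=X(M):=(\wt M\times\wt M\times S^\infty)/H, $$
and permutes the disjoint subspaces $X_h=(\Delta_h\times S^\infty)/H$, for $h\in C$. We call $X_1\simeq M$ the diagonal, and fix a thin tubular neighborhood $O$ of it.

Cochains of type $\chi^a$ on $X$ are said to have type $a$. By lemma \ref{vanishing}, they form an acyclic complex. Any cochain $x$ on $X$ gives a cochain of type $a$,
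$$ x_a:=\sum_{h\in C}\chi(h)^a\,(h^{-1})^*x, $$
and if $x$ is supported on the diagonal, then $x_a=x$ on $O$.

Let $U\in C^d(X)$ be a cocycle supported on the diagonal, which represents its Thom class. Choose $\beta_a$ of type $a$ with $\delta\beta_a=U_a$. Then $\beta_a+\beta_b$ is closed on $O$, and we set
$$ \eta_{a,b}(M):=[\beta_a+\beta_b]\in H^{d-1}(O)=H^{d-1}(M). $$
This is independent of the choices. Indeed, $\beta_a$ is unique up to a coboundary, and if $U$ changes by $\delta x$, with $x$ supported on the diagonal, then we may change $\beta_a$ by $x_a$.
\end{defn}

Now let $T$ be admissible, and set $K=\wt T/C$. Let $r$ act on $\F[\epsilon]=\F[\epsilon]/(\epsilon^2)$ by $\zeta^{-a}(1+\epsilon)$. For a smooth triangulation of $K$, the complex $\F[\epsilon]\otimes_{\Z C}C_\bullet(\wt T)$ is acyclic by lemma \ref{vanishing}. Fix lifts of the simplices of $K$, and write the Reidemeister torsion of this based complex as
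$$ \tau_a\cdot\big(1+\epsilon\,\ell_a(K)\big), \qquad \tau_a\in\F^\times,\quad \ell_a(K)\in\F. $$
A change of lifts or of the cell structure adds the same constant to all $\ell_a(K)$.

\begin{lem}\label{main-lemma}
If $T$ is admissible with boundary $M$, then
$$ \langle\xi\smile\eta_{a,b}(M),[M]\rangle=\ell_a(K)+\ell_b(K). $$
\end{lem}

We postpone the proof to the end of the section, and first deduce theorem \ref{string-thm}. Set
$$ m_a:=\frac{\zeta^a+\zeta^{-a}}{1+\zeta^a+\zeta^{-a}}, \qquad y_a:=m_a+m_{3a}. $$
We have $m_a=m_b$ exactly if $a=\pm b$. Hence
\begin{equation}\label{y-facts}
y_{-a}=y_a, \qquad y_1+y_2=m_2+m_3\neq 0.
\end{equation}

\begin{lem}\label{h-cobordism}
Let $T$ be admissible and orientable, with boundary $M$ of even dimension $d\geq 6$. Assume that $K=\wt T/C$ is a product with a factor $S^3$. Then there is an h-cobordism $W$ from $M$ to a manifold $N$, such that $M\to W\to N$ is a simple homotopy equivalence, and
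$$ \langle\xi\smile\eta_{a,b}(N),[N]\rangle=y_a+y_b. $$
\end{lem}

\begin{proof}
In $\Z D$, let $p=1+r+s$ and $p^\dagger=1+r^{-1}-s$. Then $pp^\dagger=p^\dagger p$ is the central element $\nu(r)=r^{-1}+1+r$. For $q=r+r^4+r^7+r^{10}+r^{13}$, we have $q\,\nu(r)=1+\sum_{h\in C}h$. So $p$ is invertible in $\mathbb QD$, and $(r^3-r)\nu(r)^{-1}=(r^3-r)q$. It follows that
$$ u:=(1+r^3+s)(1+r+s)^{-1}=1+(r^3-r)\,q\,p^\dagger $$
lies in $\Z D$. The same argument, with $r^3$ in place of $r$ in the definition of $p$ and $q$, shows that $u^{-1}\in\Z D$. The anti-involution $g\mapsto g^{-1}$ sends $u$ to
$$ \bar u=s\,(1+r+s)^{-1}(1+r^3+s)\,s=s\,\big(1+p^\dagger(r^3-r)q\big)\,s. $$
Units $1+xy$ and $1+yx$ have the same class in $K_1$, since both arise from $\left(\begin{smallmatrix}1&-x\\y&1\end{smallmatrix}\right)$ by elementary operations. Thus $[\bar u]=[u]$ in the Whitehead group.

By the existence theorem for h-cobordisms, there is one with $\tau(W,M)=[u]$, and by the duality theorem, $\tau(W,N)=(-1)^d[\bar u]=[u]$, see \cite[sections 10 and 11]{M}. The torsion of $M\to N$ is the difference of these two, and so vanishes.

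The manifold $T'=T\cup W$ is admissible, with boundary $N$. The complex $K$ has trivial torsion, because $S^3$ has one cell in each of the dimensions $0$ and $3$. The torsion of $\wt{T'}/C$ is therefore the determinant of $u$ in the representation
$$ r\mapsto\begin{pmatrix}z&0\\0&z^{-1}\end{pmatrix},\qquad s\mapsto\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad z=\zeta^{-a}(1+\epsilon). $$
This determinant is $\nu(z^3)/\nu(z)$. Since $\nu(z)=\nu(\zeta^a)(1+\epsilon m_a)$, its logarithmic derivative is $y_a$. Now apply lemma \ref{main-lemma} to $T'$.
\end{proof}

\begin{defn}[Equivariant coproduct]\label{def-coproduct}
Let $\Lambda M$ be the space of maps $\R/2\Z\to M$, with the involution $\gamma(t)\mapsto\gamma(-t)$, and let $I=[0,1]$. The map
$$ e:\Lambda M\times I\to M\times M,\qquad e(\gamma,t)=(\gamma(-t),\gamma(t)), $$
is equivariant for the flip of $M\times M$. Fix a Riemannian metric, and let $\mathcal U$ be the set where $\gamma(-t)$ and $\gamma(t)$ are closer than the injectivity radius. A point of $\mathcal U$ gives two loops. The first runs through $\gamma|_{[-t,t]}$ during $[-\frac12,\frac12]$, the second runs through $\gamma|_{[t,2-t]}$ during $[\frac12,\frac32]$, and both return along the shortest geodesic. This defines an equivariant map
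$$ \operatorname{cut}:(\mathcal U,\Lambda M\times\partial I)\to(\Lambda M,M)\times(\Lambda M,M). $$
With $\operatorname{Th}$ the equivariant Thom class of the diagonal, we set
\begin{gather*}
\vee:H_n^{\Z/2}(\Lambda M;\F_2)\to H_{n+1-d}^{\Z/2}\big((\Lambda M,M)\times(\Lambda M,M);\F_2\big),\\
\vee x:=\operatorname{cut}_*\big(e^*\operatorname{Th}\frown(x\times[I])\big).
\end{gather*}
As in \cite{HW}, the cap product is formed after subdividing, so that it lands in $\mathcal U$. If one forgets the involution, and rotates $\gamma$ to start at $\gamma(-t)$, this is the usual coproduct.
\end{defn}

\begin{proof}[Proof of theorem \ref{string-thm}]
Embed $D$ in $O(2)$ with $r=e^{2\pi i/14}$. Let $O(2)$ act on $S^3\times S^3$, such that rotations act by scalar multiplication on the second factor $S^3\subset\mathbb C^2$, and $s(x,y)=(-x,\bar y)$. This action is free and preserves the orientation. Let
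$$ M=(S^3\times S^3)/D\times S^{d-6}. $$
It bounds the product $T$ of $(S^3\times S^3)/D$ with a ball, and we take $N$ from lemma \ref{h-cobordism}.

Each $x\in\wt M$ gives a loop $\gamma_x(t)=e^{\pi it/14}x$ in $M$, with $\gamma_{rx}=\gamma_x$ and $\gamma_{sx}(t)=\gamma_x(-t)$. Choose a map $\kappa:\wt M/C\to S^\infty$ with $\kappa(sx)=-\kappa(x)$. Then $x\mapsto(\gamma_x,\kappa(x))$ induces a map from $M$ to the Borel construction of $\Lambda M$, and we let $\Phi$ be the image of $[M]$. The loops $\gamma_x$ are simple. The cap product which defines $\vee\Phi$ is thus carried by a collar of $M\times\partial I$ in $M\times I$, and $\vee\Phi=0$.

Let $\varphi:M\to N$ be any homotopy equivalence. A lift $\wt\varphi$ is equivariant for an automorphism of $D$, which sends $r$ to a generator $g$ of $C$. The formula
$$ E(x,t)=\big(\wt\varphi(e^{-\pi it/14}x),\ \wt\varphi(e^{\pi it/14}x),\ \kappa(x)\big) $$
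defines a map $E:M\times I\to X(N)$. Its two ends are $\varphi_0$ and $g\circ\varphi_1$, where $\varphi_0$ and $\varphi_1$ are homotopy equivalences $M\to X_1\simeq N$. For $h\in C$ with $h\neq 1,g$, the cocycle $E^*(h^{-1})^*U$ vanishes on $M\times\partial I$, and we put
$$ n_h:=\langle\xi\smile E^*(h^{-1})^*U,[M\times I]\rangle. $$
Where $E$ meets $X_h$, the two cut loops lie in the conjugacy classes of $h$ and $gh^{-1}$. Both are non-trivial, and together they determine $h$, because $g^2\neq1$. All other self-intersections give conjugacy classes of reflections. Furthermore, the first loop is based at $\varphi(x)$. So $n_h$ is the value of $(\varphi^{-1})^*\xi$, pulled back along the base point of the first loop, on one component of $\vee(\varphi_*\Phi)$.

Assume that $\vee(\varphi_*\Phi)=0$, so that all $n_h$ vanish. Let $z=\chi(g)$, and take any $\lambda_a\in\F$ with $\sum\lambda_a=\sum\lambda_az^a=0$. Then $\sum\lambda_aU_a$ is a linear combination of the $(h^{-1})^*U$ with $h\neq 1,g$. Stokes' formula for $\xi\smile E^*\sum\lambda_a\beta_a$, together with lemma \ref{h-cobordism}, gives
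\begin{align*}
0&=\Big\langle\xi\smile\varphi_0^*\sum\lambda_a\beta_a,[M]\Big\rangle+\Big\langle\xi\smile\varphi_1^*\sum\lambda_az^a\beta_a,[M]\Big\rangle\\
&=\sum\lambda_a(1+z^a)\,y_a.
\end{align*}
Hence the function $a\mapsto(1+z^a)y_a$ is a linear combination of $1$ and $z^a$. In other words, $y_a=A+B/(1+z^a)$ for constants $A,B\in\F$. But $B=y_a+y_{-a}=0$, so that $y_a$ is constant. This contradicts \eqref{y-facts}.
\end{proof}

\begin{proof}[Proof of lemma \ref{main-lemma}]
Let $n=d+1$ be the dimension of $T$. We first remove the symmetry by a transfer, and then compute a trace.

Let $Y=(\wt T\times\wt T)/C$ be the quotient by the diagonal action, and let $A\subset Y$ be the image of $\wt T\times\partial\wt T$. We have a double cover $\pi:Y\times S^\infty\to X(T)$ with transfer $\Tr$, and $\Tr\circ\,\pi^*=0$. We omit the factor $S^\infty$ from the notation. Then $\partial Y=A\cup\sigma A$, and $A\cap\sigma A$ is the preimage of $X(M)$. After straightening the corner, the diagonal $K\subset Y$ is a submanifold of codimension $n$, transverse to $\partial Y$.

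Choose a Thom cocycle $U^T\in C^n(X(T);\F_2)$, supported on the diagonal. Since $K$ meets $A$ only in $\partial A$, we have $H^\bullet(A,A\setminus K)=0$. So there is an $\F_2$-cochain $v$ on $Y$, supported on $K$, such that the cocycle
$$ V:=\pi^*U^T+\delta v $$
vanishes on $A$. As $\delta\Tr v=\Tr V$, the restriction $U$ of $\Tr v$ to $X(M)$ is a cocycle, supported on the diagonal. It represents the Thom class. Indeed, $\pi^*U=v+\sigma^*v$ is the difference of primitives of $\pi^*U^T$ on $A$ and on $\sigma A$. The Mayer--Vietoris coboundary therefore sends it to the Thom class of $\partial K$ in $\partial Y$, which is non-zero.

By lemma \ref{vanishing}, there are cochains $\theta_a$ of type $a$ on $Y$, which vanish on $A$ and satisfy $\delta\theta_a=V_a$. Then $\Tr(\theta_a+v_a)$ is a cocycle of type $a$ on $X(T)$, and it restricts to $U_a$ on $X(M)$. Write it as $\delta\gamma_a$, with $\gamma_a$ of type $a$. We may take for $\beta_a$ the restriction of $\gamma_a$. On the diagonal, $v_a=v_b$, and so $\delta(\gamma_a+\gamma_b)=\Tr(\theta_a+\theta_b)$ there. Stokes' formula on $T$ now gives
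\begin{equation}\label{unfolded}
\langle\xi\smile\eta_{a,b}(M),[M]\rangle=\langle\xi\smile(\theta_a+\theta_b),[K]\rangle.
\end{equation}

To evaluate the right side, restrict to a point of $S^\infty$. Let $O'$ be a thin tubular neighborhood of $K$ in $Y$, on which $\theta_a+\theta_b$ is closed. Choose a fine smooth triangulation of $K$. Use its simplices $e$ as cells of the first factor, and the dual cells $e^*$, together with their faces in the boundary, as cells of the second factor. The $e^*$ form a basis of $C_\bullet(K,\partial K)$. After triangulating the product cells, we may restrict all our cochains to cellular ones.

Outside of $A$, the cells of $Y$ which meet $K$ are the $e\times f^*$, where $f$ is a face of $e$. Such a cell has dimension $n+\dim e-\dim f$. So $V$ can be non-zero only on the cells $e\times e^*$. The equation $\delta V=0$ says that $V(e\times e^*)=V(f\times f^*)$, whenever $f$ is a facet of $e$. For an interior vertex $e$, the cell $e\times e^*$ is a disc transverse to $K$. Hence $V(e\times e^*)=1$ for all $e$.

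Write the boundary operator of $\F[\epsilon]\otimes_{\Z C}C_\bullet(\wt T)$, in the basis of chosen lifts, as $\partial_a+\epsilon\,\partial_a'$. Let $\Gamma_a$ be a chain contraction for $\partial_a$. By the last paragraph, $V_a$ is the perfect pairing between twisted simplices and twisted dual cells. Changing $\theta_a$ by a relative coboundary, which does not affect \eqref{unfolded}, we may therefore assume that
$$ \theta_a(x\times y)=V_a(\Gamma_ax\times y). $$

The second projection $(O',O'\cap A)\to(K,\partial K)$ is a homotopy equivalence, and it sends the relative cycle $\sum_e e\times e^*$ to the fundamental cycle. So this cycle represents $[K]$. The cup product with $\xi$ is the connecting homomorphism for the local system $\F[\epsilon]$ with holonomy $1+\epsilon\xi$, which we pull back from the first factor. Thus \eqref{unfolded} equals
$$ \sum_e\theta_a(\partial_a'e\times e^*)+\sum_e\theta_b(\partial_b'e\times e^*)=\operatorname{tr}(\Gamma_a\partial_a')+\operatorname{tr}(\Gamma_b\partial_b'). $$
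Finally, $1+\epsilon\,\Gamma_a\partial_a'$ is an isomorphism from the complex with differential $\partial_a+\epsilon\,\partial_a'$ to the one with differential $\partial_a$. Comparing torsions shows that $\operatorname{tr}(\Gamma_a\partial_a')=\ell_a(K)$.
\end{proof}

\section{The three-point case}\label{three-points}

We now turn to theorem \ref{conf-thm}. Subsection \ref{classes-section} relates $\eta$ to cup products in configuration spaces, subsection \ref{massey-section} defines the Massey products that we use, and subsection \ref{proof-section} contains the proof. Throughout, $d\geq 8$.

\subsection{Cohomology of configuration spaces}\label{classes-section}

For a closed, admissible $d$-manifold $M$, let $F_k=F_k(M)\subset\wt M^k$ be the complement of the diagonals $\{x_j=gx_i\}$, where $i\neq j$ and $g\in D$. It is the universal cover of $\Conf_k(M)$ and of $B_k(M)$, with deck groups $D^k$ and $D\wr\Sigma_k$. Unless another group is named, types refer to $C^k$. We write $\lambda=(\lambda_1,\dots,\lambda_k)\in(\Z/7)^k$ for the character $\prod\chi(h_i)^{\lambda_i}$, and $H^\bullet(F_k;\lambda)$ for the cohomology of this type.

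Let $\lambda\neq0$. By lemma \ref{vanishing}, $H^j(F_k;\lambda)\cong H^{j+1}(\wt M^k,F_k;\lambda)$. The diagonals have codimension $d$, and they meet in codimension at least $2d$. Therefore
\begin{equation}\label{low-degrees}
H^j(F_k;\lambda)=0\quad\text{for } j<d-1,
\end{equation}
and evaluation on linking spheres identifies $H^{d-1}(F_k;\lambda)$ with the functions of type $\lambda$ on the set of diagonals. The vanishing \eqref{low-degrees} holds equally for any subgroup of $D\wr\Sigma_k$ containing $C_7^k$, with a character that is non-trivial on $C_7^k$. The stabilizer of $\{x_j=gx_i\}$ in $C^k$ is given by $h_j=h_i$ if $g\in C$, and by $h_j=h_i^{-1}$ otherwise. This shows the following.

\begin{lem}\label{pairs}
If $\lambda\neq0$ and $H^{d-1}(F_k;\lambda)\neq0$, then $\lambda$ has exactly two non-zero entries, and all classes in $H^{d-1}(F_k;\lambda)$ are pulled back along the corresponding projection $F_k\to F_2$.
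\end{lem}

The group $G$ from definition \ref{def-eta} acts freely on $F_2$, and $\beta_a$ is closed away from the diagonals. It thus defines a class $\omega_a\in H_G^{d-1}(F_2;\chi^a)$. We use the same name for its image in $H^{d-1}(F_2;(-a,a))$, which is the unique class of this type with value $1$ on the linking sphere of $\Delta_1$. By uniqueness, both $(s,s)$ and the flip $\rho(x,y)=(y,x)$ take this image to $\omega_{-a}$. Note that $\sigma=\rho\circ(s,s)$. Let $\hat w\in H^1(F_2/G)$ be the class of the double cover $F_2/C^2$.

\begin{lem}\label{divisible}
If $\omega_1\omega_1$ and $\omega_1\omega_2$ are divisible by $\hat w^2$ in the twisted cohomology of $F_2/G$, then $\eta_{1,2}(M)$ is divisible by $w^2$.
\end{lem}

\begin{proof}
Restrict to $O\setminus X_1$. There the coefficients are untwisted, $\hat w$ is the restriction of $w$, and $\omega_1+\omega_2$ is the restriction of $\eta_{1,2}$. The coboundary to $H^\bullet(O,O\setminus X_1)$ is $H^\bullet(O)$-linear and sends $\omega_1$ to the Thom class. It therefore sends $\omega_1\omega_1+\omega_1\omega_2$ to $U\smile\eta_{1,2}$, and the claim follows from the Thom isomorphism.
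\end{proof}

Let $\omega_a^{ij}$ be the pull-back of $\omega_a$ along $(x_i,x_j):F_k\to F_2$, so that $\omega_a^{ji}=\omega_{-a}^{ij}$. These classes satisfy a twisted form of Arnold's relation.

\begin{lem}\label{arnold}
For distinct $i,j,l$, and $b\neq c$, we have
$$ \omega_b^{ij}\,\omega_c^{jl}+\omega_{c-b}^{jl}\,\omega_b^{il}+\omega_{b-c}^{ij}\,\omega_c^{il}=0. $$
\end{lem}

\begin{proof}
We may take $k=3$ and $(i,j,l)=(1,2,3)$. The left side has type $(-b,b-c,c)$, and by lemma \ref{vanishing}, the space $F_2\times\wt M$ has no cohomology of this type. In it, $F_3$ is the complement of the disjoint submanifolds $x_3=gx_1$ and $x_3=gx_2$. By the Gysin sequence, it is enough to check that the integrals over their linking spheres vanish, and we only need to consider $g=1$ and $g=s$. For $g=s$, all factors extend over the submanifold. Along $x_3=x_2$ the integral is $\omega_b^{12}+\omega_b^{12}=0$, and along $x_3=x_1$ it is $\omega_{c-b}^{21}+\omega_{b-c}^{12}=0$.
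\end{proof}

\subsection{Definition of the Massey products}\label{massey-section}

\begin{defn}[Null-homotopy]
Let $Z$ be a space with a free action of a finite group. Let $\omega,\omega'$ be classes of degree $d-1$ and of types $\lambda,\lambda'$, and assume that $H^{d-2}(Z;\lambda)=H^{d-2}(Z;\lambda')=0$. A \emph{null-homotopy} of $\omega\omega'$ is a triple $(x,x',P)$, where $x$ and $x'$ are cocycles representing $\omega$ and $\omega'$, and $\delta P=xx'$. We identify
\begin{equation}\label{move}
(x,x',P)\sim\big(x+\delta\gamma,\ x'+\delta\gamma',\ P+\gamma(x'+\delta\gamma')+x\gamma'+\delta\gamma''\big),
\end{equation}
where all cochains have the appropriate types.
\end{defn}

By the assumption on $H^{d-2}$, the cochains $\gamma$ and $\gamma'$ are determined by their coboundaries up to exact terms. So the null-homotopies, if there are any, form a torsor under $H^{2d-3}(Z;\lambda+\lambda')$, and each of them can be represented with any given $x$ and $x'$. They pull back along equivariant maps between such spaces. Equivariantly homotopic maps give the same pull-back, because $Z\times I\to Z$ induces a bijection.

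\begin{defn}[Trivial system]\label{def-system}
A \emph{defining system} on $F_3$ consists of cocycles $x_a^{ij}=x_{-a}^{ji}$ representing $\omega_a^{ij}$, cochains $P_{a,b}^{ij}=P_{-a,-b}^{ji}$, and cochains $R_{b,c}^{ijl}$ for $b\neq c$, such that
$$ \delta P_{a,b}^{ij}=x_a^{ij}x_b^{ij},\qquad \delta R_{b,c}^{ijl}=x_b^{ij}x_c^{jl}+x_{c-b}^{jl}x_b^{il}+x_{b-c}^{ij}x_c^{il}. $$
For $c\neq b$ and $c\neq a+b$, it gives a cochain of degree $3d-4$,
\begin{multline}\label{massey}
\mu:=x_a^{ij}R_{b,c}^{ijl}+R_{a,c-b}^{ijl}\,x_b^{il}+P_{a,b}^{ij}\,x_c^{jl}+P_{a,b-c}^{ij}\,x_c^{il}\\
+x_{c-b-a}^{jl}P_{a,b}^{il}+x_{a+b-c}^{ij}P_{c-b,b}^{il}.
\end{multline}
The ten cubic terms in $\delta\mu$ cancel in pairs, so $\mu$ is closed. We call the system \emph{trivial}, if all cocycles \eqref{massey} are exact, and if
\begin{equation}\label{s-equivariant}
P_{-1,-b}^{12}=(s,s,s)^*P_{1,b}^{12}\qquad\text{for } b=1,2,
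\end{equation}
as null-homotopies.
\end{defn}

\subsection{Proof of the non-invariance}\label{proof-section}

The proof rests on the following two statements, in which $N$ is closed, admissible and parallelizable of dimension $d$.

\begin{lem}\label{product-lemma}
Let $M=M_0\times S^3\times S^3$ have dimension $d$, where $M_0$ is closed and admissible. If $\Conf_k(N)\simeq\Conf_k(M)$ or $B_k(N)\simeq B_k(M)$ for some $k\geq3$, then $F_3(N)$ has a trivial defining system.
\end{lem}

\begin{lem}\label{hexagon-lemma}
If $F_3(N)$ has a trivial defining system, then $\eta_{1,2}(N)$ is divisible by $w^2$.
\end{lem}

We first derive the theorem from them.

\begin{proof}[Proof of theorem \ref{conf-thm}]
Fix $\xi$. Let $D$ act on $S^3\times S^3$ as in the proof of theorem \ref{string-thm}, and on $S^2\subset\R^3$ by the three sign characters corresponding to $w$, $w$ and $\xi$. Over the $8$-manifold $(S^3\times S^3\times S^2)/D$, the sum of the three associated line bundles has a nowhere vanishing section. Hence
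\begin{equation}\label{wwxi}
w^2\smile\xi=0
\end{equation}
on this manifold. Let $T_0$ be a closed tubular neighborhood of an embedding of it in $\R^{d-5}$, and set
$$ T=T_0\times S^3\times S^3,\qquad M=\partial T=\partial T_0\times S^3\times S^3. $$
Then $T$ is admissible, and $M$ is parallelizable. Take $W$ and $N$ from lemma \ref{h-cobordism}. There is a nowhere vanishing vector field on $W$, pointing inward along $M$ and outward along $N$. Its orthogonal complement restricts to $TM$ and to $TN$, so $N$ is parallelizable as well. Equation \eqref{wwxi} holds on $M$, and thus on $N$, while
$$ \langle\xi\smile\eta_{1,2}(N),[N]\rangle=y_1+y_2\neq0. $$
So $\eta_{1,2}(N)$ is not divisible by $w^2$. For $k\geq3$, the theorem now follows from lemmas \ref{product-lemma} and \ref{hexagon-lemma}.

It remains to treat $B_2$. By lemma \ref{divisible}, one of the products $\omega_1\omega_1$ and $\omega_1\omega_2$ is non-zero on $F_2(N)/G$. The Sylow $7$-subgroup $C_7^2$ of $D\wr\Sigma_2$ is characteristic. It is therefore enough to show the following, for any subgroup $G'\supset C_7^2$: on $F_2(M)/G'$, the product of two classes of degree $d-1$ vanishes, if their characters are non-trivial on $C_7^2$.

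Write $M=M_1\times S^3$, and let $B=F_2(M_1)/G'$, a manifold of dimension $2d-6$. The pairs with equal $S^3$-coordinates form a closed submanifold $B\times S^3$ of $F_2(M)/G'$. Its normal bundle has rank three and is pulled back from $B$. Its complement is a quotient of $\wt M_1^2\times\Conf_2(S^3)$, and so is acyclic for our characters by lemma \ref{vanishing}. The two classes are thus Gysin images of classes $x,x'$ of degree $d-4$ on $B\times S^3$, and these are pulled back from $B$, by \eqref{low-degrees} for $M_1$. Their product is the Gysin image of $xx'$ times the Euler class of the normal bundle. This is a class of degree $2d-5$ from $B$, and so it vanishes.
\end{proof}

\begin{proof}[Proof of lemma \ref{product-lemma}]
The group $S=S^3\times S^3$ acts diagonally on $F_k(M)$ by left translation. Let $Q_k$ be the quotient, a manifold of dimension $kd-6$. There is a $D^k$-equivariant homeomorphism $F_k(M)\cong S\times Q_k$. The computation of the cohomology in degrees $\leq d-1$ from subsection \ref{classes-section} applies without change to $Q_k\subset\wt M^k/S$. In particular, all classes of non-zero type in $H^{d-1}(F_2(M))$ come from $Q_2$.

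Lift the given equivalence to $f:F_k(N)\to F_k(M)$. In either deck group, $C_7^k$ is the largest normal $7$-subgroup, and $C^k$ is its centralizer. So $f$ is equivariant for an automorphism of $C^k$. For $i,j\leq3$, the class $\omega_a^{ij}$ corresponds under $f$ to a class of some type $a\lambda^{ij}\neq 0$ on $F_k(M)$, where $\lambda^{12}+\lambda^{23}=\lambda^{13}$. By lemma \ref{pairs}, each $\lambda^{ij}$ has exactly two non-zero entries. The positions of these entries for $\lambda^{12}$ and $\lambda^{23}$ cannot be disjoint, so all of them lie in a set of three indices. Let
$$ g:F_k(N)\to F_k(M)\to F_3(M)\to Q_3 $$
be $f$, followed by the projection to these three indices. Then $g^*$ is injective on the cohomology of each type. Indeed, $F_3(M)\to Q_3$ has an equivariant section, and so has $F_k(M)\to F_3(M)$, by adding points close to the last one along a nowhere vanishing vector field.

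By lemma \ref{pairs}, we have $\omega_a^{ij}=g^*\bar\omega_a^{ij}$, where for fixed $i,j$ all classes $\bar\omega_a^{ij}$ are pulled back along the same projection $Q_3\to Q_2$. Since $\dim Q_2<2d-2$, we get $\bar\omega_a^{ij}\bar\omega_b^{ij}=0$. By the injectivity of $g^*$, these classes also satisfy $\bar\omega_a^{ji}=\bar\omega_{-a}^{ij}$ and the relation of lemma \ref{arnold}. The deck transformation of $F_k(M)$ which corresponds to $(s,\dots,s)$ inverts $C_7^k$. It therefore lies in $D^k$, and induces a transformation $\bar s$ of $Q_3$ with $\bar s^*\bar\omega_a^{ij}=\bar\omega_{-a}^{ij}$.

We can thus choose the cochains of definition \ref{def-system} on $Q_3$, and do so in such a way that $P_{-1,-b}^{12}$ represents the null-homotopy $\bar s^*P_{1,b}^{12}$, for $b=1,2$. Since $\dim Q_3<3d-4$, all cocycles \eqref{massey} are exact on $Q_3$. Pulling back along $g$, and then along a section $F_3(N)\to F_k(N)$ as above, gives a trivial system.
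\end{proof}

\begin{proof}[Proof of lemma \ref{hexagon-lemma}]
Fix a parallelization of $N$, and write $p+v$ for $\exp_p(v)$, where $v\in\R^d$ is small. Let $\varepsilon$ be a sufficiently small positive continuous function on $B_2(N)$, and let $v_0\in S^{d-1}$. Throughout, $(a,b)$ is one of $\pm(1,1)$ and $\pm(1,2)$, so that $a+b\neq0$.

\begin{enumerate}
\item\label{step-sections}
We first pass from $F_3$ to $F_2$. Consider the two sections
$$ \iota_1(p,q)=(p,q,p+\varepsilon v_0),\qquad\iota_2(p,q)=(p,q,q+\varepsilon v_0) $$
of the projection $\operatorname{pr}:F_3\to F_2$. We claim that $\iota_1^*z=\iota_2^*z$ for every class $z\in H^{2d-3}(F_3;(-c,c,0))$.

Let $L=\wt N/C$. Small configurations around a point give a map $L\times\Conf_3(\R^d)\to F_3/C^3$, along which the coefficients become untwisted. The cohomology of $\Conf_3(\R^d)$ lies in the degrees $0$, $d-1$ and $2d-2$, with the standard basis $\alpha_{12},\alpha_{13},\alpha_{23}$ in degree $d-1$. So $z$ pulls back to $\sum z_{ij}\times\alpha_{ij}$, with $z_{ij}\in H^{d-2}(L)$. The classes $z_{13}$ and $z_{23}$ are restrictions of the integrals of $z$ over the linking spheres of $x_3=x_1$ and $x_3=x_2$. These integrals lie in $H^{d-2}(F_2;(-c,c))$, which is zero. Thus $\iota_1^*z$ and $\iota_2^*z$ both restrict to $z_{12}\times\alpha_{12}$ on $L\times\Conf_2(\R^d)$. This restriction is injective by the Gysin sequence, since $L\times L$ is acyclic for the type $(-c,c)$, and so is the image of $\Delta_s$, which carries the character $\chi^{\pm2c}$. This proves the claim.

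Applying it to the difference of $P_{a,b}^{12}$ and $\operatorname{pr}^*\iota_1^*P_{a,b}^{12}$ shows that the null-homotopies $\iota_1^*P_{a,b}^{12}$ and $\iota_2^*P_{a,b}^{12}$ agree. The same holds for any order of the indices. We may therefore define a null-homotopy $\Pi_{a,b}^{ij}$ of $\omega_a\omega_b$ on $F_2$, by pulling back $P_{a,b}^{ij}$ along the map which sets $(x_i,x_j)=(p,q)$ and puts the third point close to either $p$ or $q$. By definition \ref{def-system},
\begin{equation}\label{flip}
\Pi_{a,b}^{ji}=\rho^*\Pi_{-a,-b}^{ij},\qquad\Pi_{-1,-b}^{12}=(s,s)^*\Pi_{1,b}^{12}.
\end{equation}

\item
Next we show that
\begin{equation}\label{collision}
\Pi_{a,b}^{ij}=\Pi_{a,b}^{il}.
\end{equation}
Consider the map $S^{d-1}\times F_2\to F_3$ given by $(x_i,x_j,x_l)=(p,q,q+\varepsilon v)$. Model the sphere by the simplicial set $\Delta^{d-1}/\partial\Delta^{d-1}$ with vertex $v_0$. Its cochain algebra is $\F[\alpha]/(\alpha^2)$, with $\alpha$ of degree $d-1$. The Eilenberg--Zilber shuffle map is a map of coalgebras \cite[section 17]{EM}. Its dual thus gives a map of differential graded algebras
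$$ C^\bullet(F_3)\to\F[\alpha]/(\alpha^2)\otimes C^\bullet(F_2),\qquad x\mapsto x'+\alpha\cdot\Res x, $$
where $x'$ is the pull-back at $v=v_0$. By step \eqref{step-sections} and homotopy invariance, $(P_{a,b}^{ij})'$ and $(P_{a,b}^{il})'$ represent the two sides of \eqref{collision}.

For every $c$, the $0$-cocycles $\Res x_c^{ij}$ and $\Res x_c^{il}$ have non-zero type, and so vanish, whereas $\Res x_c^{jl}=1$. Now take $c=-a$ in \eqref{massey}. The residues of the four cochains $P$ in $\mu$ are cocycles of degree $d-2$. Their types are $(-n,n)$, where $n$ is $a+b$, $a+b-c$ or $c$, and so they are exact by \eqref{low-degrees}. The cochains $\gamma=\Res R_{a,c-b}^{ijl}$ and $\gamma'=\Res R_{b,c}^{ijl}$ satisfy
$$ \delta\gamma=(x_a^{ij})'+(x_a^{il})',\qquad\delta\gamma'=(x_b^{ij})'+(x_b^{il})'. $$
Modulo coboundaries, we obtain
$$ \Res\mu\equiv(x_a^{ij})'\,\gamma'+\gamma\,(x_b^{il})'+(P_{a,b}^{ij})'+(P_{a,b}^{il})'. $$
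Since $\mu$ is exact, this is precisely the identification \eqref{move}, and \eqref{collision} follows.

\item
Three collisions interchange two points. For $a=1$, equations \eqref{flip} and \eqref{collision} give
\begin{align*}
\Pi_{a,b}^{12}&=\Pi_{a,b}^{13}=\rho^*\Pi_{-a,-b}^{31}=\rho^*\Pi_{-a,-b}^{32}=\Pi_{a,b}^{23}\\
&=\Pi_{a,b}^{21}=\rho^*\Pi_{-a,-b}^{12}=\sigma^*\Pi_{a,b}^{12}.
\end{align*}
Represent $\Pi_{a,b}^{12}$ by a triple $(x,x',P)$, where $x$ and $x'$ are $\sigma$-invariant cocycles representing $\omega_a$ and $\omega_b$ on $F_2/G$. Then the last equation says that $P+\sigma^*P$ is exact.

In the transfer sequence of the double cover $F_2/C^2\to F_2/G$, the connecting homomorphism is the product with $\hat w$. The cochain $\Tr P$ is closed, and $\delta P=xx'$ shows that $\omega_a\omega_b=\hat w\smile[\Tr P]$. The class $[\Tr P]$ pulls back to $[P+\sigma^*P]=0$, and so is itself divisible by $\hat w$. Hence $\omega_1\omega_1$ and $\omega_1\omega_2$ are divisible by $\hat w^2$, and lemma \ref{divisible} completes the proof.\qedhere
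\end{enumerate}
\end{proof}

\end{document}
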